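# Families of Affine Planes over a Curve

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $f:Y\to S$ be a flat separated morphism of finite type, where $S$ is a noetherian scheme of dimension one and $Y$ is a scheme or an algebraic space. We prove that if every geometric fibre of $f$ is a disjoint union of affine planes, then $f$ is affine. There is no restriction on the characteristic. Thus Sathaye's theorem on $\mathbb A^2$-fibrations holds without its affineness hypothesis, and Fieseler's affineness criterion for surfaces extends to threefolds. We also extend Kaliman's theorem on proper additive group actions on $\mathbb C^4$ to split unipotent groups over any Dedekind domain. The main theorem fails if either the base or the fibres have larger dimension.

AMS (2020) Classification. 14R25, 14R10, 14R20, 14G22.

## 0. Introduction

Suppose that all fibres of a flat separated morphism $f:Y\to S$ are affine $n$-spaces. Must $f$ be affine? The structure theorems for such families, for instance those of Sathaye [Sa] and Asanuma [As], take this as a hypothesis. When $S$ is a smooth variety of dimension $d\ge 1$, the answer is known in three cases.

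(1) If $n=1$, then $f$ is affine (compare [KW], [DMO]).

(2) If $n\ge 2$ and $d\ge 2$, then $f$ need not be affine. Winkelmann [Wi] found a smooth contractible fourfold which is not affine, and it is a family of planes over $\mathbb A^2$.

(3) If $n\geq 3$, then $f$ need not be affine even for $d=1$. The same fourfold is a family of $3$-spaces over $\mathbb A^1$.

We settle the remaining case, that of planes over a curve. It is the fibred case of a well-known problem. Smooth contractible complex surfaces are affine [Fu2], while non-affine contractible varieties exist from dimension four on ([Wi], [AD]). Whether smooth $\mathbb A^1$-contractible threefolds are affine is listed as an open problem in [MV]. We do not solve that problem for arbitrary threefolds.

We also allow disconnected fibres. For lines instead of planes this is the setting of Fieseler [Fi]: the total space of an $\mathbb A^1$-bundle over an affine curve with finitely many multiplied points is affine as soon as it is separated.

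The question reduces to the following local situation.

**(BA)** $R$ is a complete discrete valuation ring with uniformizer $t$, fraction field $K$ and algebraically closed residue field $k$. $Y$ is a separated algebraic space, flat and of finite type over $R$. Its generic fibre is $Y_K=\operatorname{Spec}K[x,z]$. Its closed fibre is $W=W_1\sqcup\dots\sqcup W_r$, where $r\ge 0$ and $W_i\cong\mathbb A^2_k$.

Put $Y^{(i)}=Y-\bigcup_{j\ne i}W_j$. Let $B_i\subset \bar K^2$ be the set of $\bar K$-points of $Y_K$ which specialize to a point of $W_i$.

**Proposition.** *Assume (BA) and fix $i$. Then $Y^{(i)}$ is affine. Moreover, after an affine change of the variable $x$, there is a polynomial $F$ in $z$, with coefficients in the Tate algebra $K\langle x\rangle$, such that*
$$B_i=\{(a,b)\in\bar K^2:\ |a|\le 1,\ |F(a,b)|\le 1\}.$$

From it we obtain two theorems.

**Theorem A.** *Let $S$ be a noetherian scheme of dimension at most one. Let $Y$ be an algebraic space and $f:Y\to S$ a flat separated morphism of finite type. If every geometric fibre of $f$ is a disjoint union of affine planes, then $f$ is affine. In particular, $Y$ is a scheme.*

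**Theorem B.** *Let $R$ be a Dedekind domain.*

*(1) Suppose that $\mathbb Q\subset R$. Then every separated algebraic space, flat and of finite type over $R$, whose geometric fibres are affine planes is the total space of a vector bundle of rank two on $\operatorname{Spec}R$.*

*(2) Let $X$ be a flat separated $R$-scheme of finite type whose geometric fibres are isomorphic to $\mathbb A^{m+2}$. Let a split unipotent $R$-group $U$ of relative dimension $m$ act freely and properly on $X$. Then $X$ is equivariantly isomorphic to $U\times_RY$, where $Y$ is an affine $R$-scheme with trivial action whose geometric fibres are affine planes.*

For example, a complex threefold with a morphism to $\mathbb A^1$ whose scheme-theoretic fibres are all planes is isomorphic to $\mathbb A^3$. For $R=\mathbb C[t]$, $X=\mathbb A^3_R$ and $U=\mathbb G_a$, Theorem B gives Kaliman's theorem [Ka] that a proper $\mathbb G_a$-action on $\mathbb C^4$ preserving a coordinate is a translation. The triangular case is due to Dubouloz, Finston and Jaradat [DFJ]. These are the closest earlier results that we know. They concern families which arise as quotients, in characteristic zero.

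The usual affineness criteria are hard to apply here, because nothing is assumed about a completion of $Y$. So we construct functions directly. The sets $B_i$ are disjoint embedded bidiscs, and the issue is whether their union is polynomially convex. Over $\mathbb C$ this can fail for one bidisc (Wermer [We]) and for three disjoint convex polydiscs (Kallin [Kal], Rosay [Ro]). Following the classical use of the second Cousin problem, we take a disc in $B_i$ which is finite over the $x$-axis and write down its equation. A nowhere vanishing function on a non-archimedean bidisc is a constant times a function congruent to $1$. Hence this equation restricts to a power of a coordinate on $W_i$. The passage from one bidisc to several is a version of Kallin's separation argument.

Section 1 contains an affineness criterion and the reduction to (BA). In section 2 we construct $F$. In section 3 we prove the theorems and give examples showing that they are sharp.

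**Convention.** Fibres are scheme-theoretic, and a disjoint union may be empty. A split unipotent group is a successive extension of copies of $\mathbb G_a$. An action is free and proper if $U\times_R X\to X\times_RX$ is a closed immersion. Under (BA), $|\cdot|$ is the absolute value of $\bar K$ and $\bar R$ is its valuation ring.

## 1. Preliminary lemmas

**Lemma 1.** *Let $R$ be a discrete valuation ring and $Y$ a separated algebraic space, flat and of finite type over $R$. Suppose that the generic fibre $Y_K$ and the closed fibre $W$ are affine. If $\mathcal O(W)$ is integral over the image of $\mathcal O(Y)$, then $Y$ is affine.*

*Proof.* Put $A=\mathcal O(Y)$. Since $Y$ is quasi-compact and separated, $A[1/t]=\mathcal O(Y_K)$. By flatness the sequence
$$0\longrightarrow\mathcal O_Y\xrightarrow{\ t\ }\mathcal O_Y\longrightarrow\mathcal O_W\longrightarrow 0$$
is exact, so $A/tA\subset\mathcal O(W)$.

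Choose $g_1,\dots,g_N\in A$ which generate the $K$-algebra $\mathcal O(Y_K)$. Include among them lifts of the coefficients of integral equations for a finite set of generators of $\mathcal O(W)$. Then $(g_1,\dots,g_N):Y\to\mathbb A^N_R$ is separated and quasi-finite. By Zariski's Main Theorem ([Kn], II.6), $Y$ is a quasi-affine scheme. So $Y\to\operatorname{Spec}A$ is an open immersion.

Its image contains $\operatorname{Spec}A[1/t]$. It also contains $\operatorname{Spec}A/tA$, because $A/tA\subset\mathcal O(W)$ is an integral extension. Hence $Y=\operatorname{Spec}A$. Q.E.D.

**Lemma 2.** *Theorem A holds if every $Y$ satisfying (BA) is affine.*

*Proof.* We use three standard facts.

(a) Affineness of a morphism descends along faithfully flat quasi-compact base change.

(b) If $Y\times_S\operatorname{Spec}\mathcal O_{S,s}$ is affine, then $f$ is affine over a neighbourhood of $s$ ([Ry], Theorem C).

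(c) An algebraic space which receives a finite surjection from an affine scheme is affine (Chevalley's theorem, [Ry], Theorem 8.1).

By (b) and (a) we may assume that $S$ is the spectrum of a complete local ring. If it has dimension zero, then (c) reduces us to a field, and (a) applies. Otherwise the normalization of $S_{\rm red}$ is finite over $S$ and is a disjoint union of spectra of complete discrete valuation rings. By (c) we may assume that $S=\operatorname{Spec}R$ for one such ring.

By (a) we may enlarge $R$ so that its residue field is algebraically closed. After a further finite extension, $Y_K$ is a disjoint union of copies of $\mathbb A^2_K$.

The morphism $f$ is flat with smooth fibres, so $Y$ is regular and its connected components are irreducible. The generic fibre of each component is dense in it, hence is a single plane. Thus each component satisfies (BA). Q.E.D.

Let $T=K\langle u,v\rangle$ be the Tate algebra, $\|\cdot\|$ its Gauss norm, and $T^\circ=R\langle u,v\rangle$. We regard elements of $T$ as functions on $\mathbb B=\bar R^2$.

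**Lemma 3.** *Let $H\in T$.*

*(1) If $H$ has no zero on $\mathbb B$, then $H=c(1+th)$ with $c\in K^*$ and $h\in T^\circ$.*

*(2) If $H$ has a zero on $\mathbb B$, then it has infinitely many.*

*(3) If the zero set of $H$ is $\{v=0\}$, then $H=cv^e(1+th)$ with $e\ge1$, $c\in K^*$ and $h\in T^\circ$.*

*Proof.* By [BGR], Chapters 5 and 7, $T$ is a noetherian factorial Jacobson ring. Its maximal ideals have height two and are the kernels of the evaluations at points of $\mathbb B$. Its units are the elements $c(1+th)$. This gives (1).

If $H$ is not a unit, then $T/(H)$ is a Jacobson ring of positive dimension, which gives (2). In (3), $H$ is a non-unit which divides a power of the prime element $v$. Q.E.D.

Now assume (BA). The space $Y\otimes R/t^n$ is a disjoint union of thickenings $W_{i,n}$ of the $W_i$, and these are affine by (c). Lift two coordinates of $W_i$ compatibly to all the $W_{i,n}$. The resulting maps
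$$(R/t^n)[u,v]\longrightarrow\mathcal O(W_{i,n})$$
are isomorphisms modulo $t$ between flat $R/t^n$-modules, hence isomorphisms. So $\varprojlim_n\mathcal O(W_{i,n})=T^\circ$.

Restricting functions and inverting $t$, we get homomorphisms $\iota_i:K[x,z]\to T$. Put
$$\|g\|_i=\|\iota_i(g)\|,\qquad \Phi_i=(\iota_i(x),\iota_i(z)):\mathbb B\longrightarrow\bar K^2 .$$

**Lemma 4.** *(1) A polynomial $g\in K[x,z]$ is regular on $Y$ if and only if $\|g\|_i\le1$ for all $i$. In that case $g|_{W_i}$ is the reduction of $\iota_i(g)$ modulo $t$.*

*(2) Each $\Phi_i$ is injective with image $B_i$, and the sets $B_i$ are pairwise disjoint.*

*Proof.* (1) Write $g=g_0/t^n$ with $g_0\in\mathcal O(Y)$. By flatness, $g_0$ is divisible by $t^n$ in $\mathcal O(Y)$ exactly when it vanishes on $Y\otimes R/t^n$. This means that $\iota_i(g_0)\in t^nT^\circ$ for all $i$. The last assertion is the definition of $\iota_i$.

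(2) Let $R'$ be the valuation ring of a finite extension $K'$ of $K$. Then
$$Y(R')=\varprojlim_nY(R'/t^n).$$
Indeed, $R'$ and the $R'/t^n$ are henselian with residue field $k$. So the points through a given $k$-point lift uniquely to a pointed affine étale chart, where the equality is clear.

Thus $Y(R')$ is the disjoint union of $r$ copies of $(R')^2$. At the point $p$ of the $i$-th copy, a function $g\in\mathcal O(Y)$ has the value $\iota_i(g)(p)$, since this holds modulo every $t^n$. So the corresponding $K'$-point is $\Phi_i(p)$, and $\Phi_i(\mathbb B)=B_i$. Since $Y$ is separated, $Y(R')\to Y(K')$ is injective. This gives the other assertions. Q.E.D.

## 2. Construction of the function $F$

Assume (BA) and fix $i$. In this section we replace $Y$ by $Y^{(i)}$, so that $r=1$, and we drop the index $i$.

The series $\iota(x)$ is not constant. Otherwise $\iota(z)-\iota(z)(0)$ would have exactly one zero, by the injectivity of $\Phi$, contrary to Lemma 3(2). Replacing $x$ by $(x-\alpha)/\beta$ with $\alpha\in K$ and $\beta\in K^*$, we may therefore assume
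$$\iota(x)(0)=0,\qquad\|\iota(x)\|=1.\tag{$*$}$$
The reduction $\bar x\in k[u,v]$ of $\iota(x)$ is then not constant. Since $k$ is infinite, after a substitution from $GL_2(R)$ in $u,v$ we may assume that both $\bar x(u,0)$ and $\bar x(0,v)$ are nonconstant. Put
$$\varphi(u)=\iota(x)(u,0),\qquad \psi(u)=\iota(z)(u,0),\qquad \delta=\deg\bar x(u,0)\ge 1.$$

Consider the homomorphism $R\langle X\rangle\to R\langle u\rangle$ given by $X\mapsto\varphi$. Modulo $t$ it makes $k[u]$ a free $k[X]$-module with basis $1,u,\dots,u^{\delta-1}$. Both rings are $t$-adically complete and have no $t$-torsion. Hence $R\langle u\rangle$ is free over $R\langle X\rangle$ with the same basis. Let
$$P(X,Z)\in K\langle X\rangle[Z]$$
be the characteristic polynomial of multiplication by $\psi$ on the free $K\langle X\rangle$-module $K\langle u\rangle$. It is monic of degree $\delta$ in $Z$.

For $a\in\bar R$, the polynomial $P(a,Z)$ is the characteristic polynomial of $\psi$ on the finite $\bar K$-algebra $K\langle u\rangle\otimes_{K\langle X\rangle}\bar K$, where $X$ acts on $\bar K$ by $a$. The points of this algebra are the $s\in\bar R$ with $\varphi(s)=a$. So the roots of $P(a,Z)$ are the corresponding values $\psi(s)$. In other words,
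$$\{(a,b)\in\bar R\times\bar K:\ P(a,b)=0\}=\Phi(\bar R\times\{0\}).\tag{1}$$

By $(*)$ we can form $H=P(\iota(x),\iota(z))\in T$. By (1) and the injectivity of $\Phi$, the zero set of $H$ is exactly $\{v=0\}$. By Lemma 3(3), $H=cv^e(1+th)$. Define $F=P/c$. Then
$$F(\iota(x),\iota(z))=v^e(1+th),\qquad e\ge 1,\quad h\in T^\circ.\tag{2}$$

The finitely many coefficients of $F$ are limits of polynomials in $X$. Truncating them far enough, we obtain $g\in K[x,z]$ with $\|\iota(g)-v^e\|<1$. By Lemma 4(1), $g$ is regular on $Y$ and restricts to $v^e$ on $W$. Exchanging $u$ and $v$, we see that a positive power of $u$ also extends to $Y$. By Lemma 1, $Y$ is affine.

It remains to describe $B$. By $(*)$ and (2), the inequalities $|x|\le1$ and $|F|\le1$ hold on $B$. Conversely, suppose that
$$|a|\le1,\qquad |F(a,b)|\le1,\qquad (a,b)\notin B.$$
Let $\zeta$ be a root of $F(a,Z)$ nearest to $b$. By (1) we have $(a,\zeta)\in B$, so $\zeta\ne b$.

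Let $b'\in\bar K$ satisfy $|b'-\zeta|<|b-\zeta|$. Then $|b'-b|=|b-\zeta|$. Hence $|b'-\zeta'|\le|b-\zeta'|$ for every root $\zeta'$, with strict inequality for $\zeta'=\zeta$. Therefore
$$|b'-\zeta|<|b-\zeta|\ \Longrightarrow\ |F(a,b')|<1.\tag{3}$$

Let $g_1,\dots,g_N$ generate the $R$-algebra $\mathcal O(Y)$. Since $Y$ is affine, $B$ is the set where all $|g_m|\le1$. Write
$$g_m(a,\zeta+s)=\sum_{\nu\ge 0} c_{m\nu}s^\nu .$$
We have $|c_{m0}|\le1$ for all $m$, and $|g_m(a,b)|>1$ for some $m$. Hence there is $\rho\in\bar K^*$ with
$$|\rho|<|b-\zeta|,\qquad \max_{m,\ \nu\ge1}|c_{m\nu}\rho^\nu|=1 .$$
All the points $(a,\zeta+\rho s)$ with $s\in\bar R$ lie in $B$. They specialize to infinitely many points of $W$, because one of the polynomials $g_m(a,\zeta+\rho s)$ has nonconstant reduction.

On the other hand, by (2) and (3) these specializations satisfy $v=0$ and $\bar x(u,0)=\bar a$, where $\bar a$ is the residue of $a$. There are only finitely many such points. This contradiction proves the following.

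**Proposition.** *Assume (BA), fix $i$, and normalize $x$ so that $\iota_i(x)(0)=0$ and $\|x\|_i=1$. Then $Y^{(i)}$ is affine, and there is $F\in K\langle X\rangle[Z]$ with*
$$B_i=\{(a,b)\in\bar K^2:\ |a|\le1,\ |F(a,b)|\le1\}.$$

**Remark 1.** The relative dimension is used in (1). The image of a coordinate disc is a divisor, and it is finite over a base which is again a disc. In relative dimension three the base would be the image of a polydisc under two functions, and this need not be a polydisc.

## 3. Structure of families of planes

**Theorem 1.** *Under (BA), $Y$ is affine.*

*Proof.* We use induction on $r$. If $r=0$, then $Y=Y_K$. The case $r=1$ is in the Proposition. Let $r\ge2$.

Let $a_j$ be the constant term of $\iota_j(x)$. Number the components so that $\|x-a_1\|_1$ is the largest of the numbers $\|x-a_j\|_j$. Normalize $x$ as in the Proposition for $i=1$, and take the corresponding $F$. With the new $x$ and $a_j$, we have $\|x-a_j\|_j\le1$ for all $j$. The indices $j\ge2$ are of two kinds.

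*First kind: $|a_j|\le1$.* Then $\|x\|_j\le1$. Since $B_j\cap B_1=\emptyset$, the Proposition gives $|F|>1$ on $B_j$. By Lemma 3(1),
$$F(\iota_j(x),\iota_j(z))\in c_j(1+tT^\circ)$$
for some $c_j\in K$ with $|c_j|>1$. Truncating the coefficients of $F$, choose one polynomial $g\in K[x,z]$ such that $\|g\|_1\le1$ and $\iota_j(g)\in c_j(1+tT^\circ)$ for all $j$ of the first kind. Put $h_j=1-g/c_j$.

*Second kind: $|a_j|>1$.* Put $c_j=a_j$. Then $\iota_j(x)\in c_j(1+tT^\circ)$. Put $h_j=1-x/c_j$.

Order the indices $j\ge 2$ so that those of the first kind come first and $|c_j|$ is nondecreasing within each kind. Then
$$\|h_j-1\|_1<1,\qquad \|h_j\|_j<1,\qquad \|h_j\|_i\le1\quad\text{for }2\le i<j.$$
Choose positive integers $n_2,\dots,n_r$ successively so that $\|h_2^{n_2}\cdots h_j^{n_j}\|_j<1$ for every $j$. The polynomial $\varepsilon=h_2^{n_2}\cdots h_r^{n_r}$ then satisfies
$$\|\varepsilon-1\|_1<1,\qquad\|\varepsilon\|_j<1\quad\text{for }j\ge2 .$$
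By Lemma 4(1), $\varepsilon$ is regular on $Y$. It equals $1$ on $W_1$ and $0$ on the other $W_j$.

The open set $\{\varepsilon\ne0\}$ is a principal open subset of $Y^{(1)}$, which is affine by the Proposition. The open set $\{\varepsilon\ne1\}$ is a principal open subset of $Y-W_1$, which is affine by induction. So $\varepsilon:Y\to\mathbb A^1_R$ is an affine morphism, and $Y$ is affine. Q.E.D.

Together with Lemma 2, this proves Theorem A.

**Remark 2.** Let $C'$ be obtained from a smooth affine curve over an algebraically closed field by replacing finitely many points with several copies of each. By Theorem A, the total space of an $\mathbb A^2$-bundle over $C'$ is affine if and only if it is separated. The transition functions may be arbitrary polynomial automorphisms. This is the analogue for threefolds of the criterion in [Fi].

**Theorem 2.** *Let $R$ be a Dedekind domain containing $\mathbb Q$. Let $Y$ be a separated algebraic space, flat and of finite type over $R$, whose geometric fibres are affine planes. Then $Y\cong\operatorname{Spec}\operatorname{Sym}_RM$ for a projective $R$-module $M$ of rank two.*

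*Proof.* By Theorem A, $Y=\operatorname{Spec}A$. In characteristic zero the plane has no nontrivial forms [Kam], so each fibre is a plane over its residue field.

Sathaye's theorem [Sa] says that a finitely generated flat algebra over a discrete valuation ring containing $\mathbb Q$ is a polynomial ring in two variables if both of its fibres are. So $A_{\mathfrak m}\cong R_{\mathfrak m}[u,v]$ for every maximal ideal $\mathfrak m$ of $R$. A finitely presented locally polynomial algebra is the symmetric algebra of a projective module [BCW]. Q.E.D.

**Remark 3.** Local triviality fails in positive residue characteristic, by examples of Asanuma [As]. So Theorem A holds in situations where $f$ is not a bundle.

For group actions we need the following consequence of known results on surfaces.

**Lemma 5.** *Let a split unipotent group $U$ of dimension $m$ over an algebraically closed field $k$ act freely and properly on $\mathbb A^{m+2}$. Then $Q=\mathbb A^{m+2}/U$ is isomorphic to $\mathbb A^2$.*

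*Proof.* The quotient $Q$ is a smooth separated algebraic space of dimension two, hence a scheme ([Kn], V.4). The torsor $\mathbb A^{m+2}\to Q$ is trivial over affine open sets and has fibre $\mathbb A^m$. Therefore $\operatorname{Pic}Q=0$, and $H^3(Q,\mathbb Q_\ell)=0$ for $\ell\neq\operatorname{char}k$.

The complement of any nonempty affine open subset of $Q$ is the support of a divisor, and this divisor is principal. So $Q$ is quasi-affine. The ring $\mathcal O(Q)$ is the intersection of a polynomial ring with a subfield of transcendence degree two. By Zariski's finiteness theorem [Za], it is finitely generated.

Let $\bar Q=\operatorname{Spec}\mathcal O(Q)$ and $E=\bar Q-Q$. The surface $\bar Q$ is normal and has the same regular functions as $Q$, so $E$ is finite. In the exact sequence
$$0=H^0_c(\bar Q,\mathbb Q_\ell)\longrightarrow H^0(E,\mathbb Q_\ell)\longrightarrow H^1_c(Q,\mathbb Q_\ell),$$
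the last group vanishes by Poincaré duality. Hence $E=\emptyset$ and $Q$ is affine.

It follows that $Q\times\mathbb A^m\cong\mathbb A^{m+2}$. By the cancellation theorem for the plane ([Fu1] and [MS], and [Ru] in positive characteristic), $Q\cong\mathbb A^2$. Q.E.D.

**Theorem 3.** *Let $R$ be a Dedekind domain, and let $X$ be a flat separated $R$-scheme of finite type with geometric fibres $\mathbb A^{m+2}$. Let a split unipotent $R$-group $U$ of relative dimension $m$ act freely and properly on $X$. Then $Y=X/U$ is an affine scheme whose geometric fibres are planes, and $X\cong U\times_RY$ equivariantly.*

*Proof.* Since the action is free, $Y$ is an algebraic space and $X\to Y$ is a $U$-torsor [Ar]. Thus $Y$ is flat and of finite type over $R$, and its formation commutes with base change. The diagonal of $Y$ pulls back to the closed immersion $U\times_RX\to X\times_RX$, so $Y$ is separated.

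By Lemma 5 its geometric fibres are planes, so $Y$ is affine by Theorem A. A torsor under a split unipotent group over an affine scheme is trivial. Q.E.D.

Theorems 2 and 3 make up Theorem B. We can now list all the cases of the opening question.

**Theorem 4.** *Fix a field $k$ and integers $d,n\ge1$. The following are equivalent.*

*(1) Every flat separated morphism of finite type from a scheme $Y$ to a smooth $k$-variety $S$ of dimension $d$, with geometric fibres $\mathbb A^n$, is affine.*

*(2) Either $n=1$ or $(d,n)=(1,2)$.*

*Proof.* The case $(d,n)=(1,2)$ is Theorem A.

We recall the argument for $n=1$. Working étale locally on $S$, we may assume that $S$ is connected and that there is a section $\sigma$. The generic fibre becomes $\mathbb A^1$ over a finite extension, so its Picard group is torsion. Since the fibres are integral, every vertical divisor comes from $S$. Hence, locally on $S$, there is a regular function $g$ with divisor $N\sigma$ for some $N\ge 1$.

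On each geometric fibre, $g$ is a polynomial of degree $N$. So $g:Y\to\mathbb A^1_S$ is separated, flat and quasi-finite of constant degree. Such a morphism is finite ([DR], II.1.19), so $Y$ is affine over $S$.

For $(d,n)=(2,2)$ and $(1,3)$, statement (1) fails by Example 1 below. The other counterexamples are obtained by taking products with affine spaces. Q.E.D.

We end with three examples.

**Example 1** (Winkelmann [Wi]; see also [AD]). Let
$$Y=\{x_1y_1+x_2y_2=z(z+1)\}-\{x_1=x_2=0,\ z=-1\}.$$
It is the complement of a plane in a smooth affine fourfold, so it is not affine.

The map $(x_1,x_2):Y\to\mathbb A^2$ is smooth, because $x_1$, $x_2$ and $2z+1$ have no common zero on $Y$. Away from the origin one can eliminate $y_1$ or $y_2$, and over the origin $z=0$. So all its fibres are planes.

The fibres of $x_1:Y\to\mathbb A^1$ are isomorphic to $\mathbb A^3$. This is clear for $x_1\ne0$. On the fibre $x_1=0$, the functions $y_1$, $x_2$ and $s=z/x_2=y_2/(z+1)$ are coordinates.

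**Example 2.** Remark 2 fails for $\mathbb A^3$-bundles. The following is Kallin's example [Kal], carried over to a ring $R$ as in (BA). Glue the three copies of $\mathbb A^3_R$ with coordinate rings
$$R\Big[tz_1,\frac{z_2}{t},\frac{z_3}{t}\Big],\qquad R\Big[\frac{z_1}{t},tz_2,\frac{z_3-1}{t}\Big],\qquad R\Big[\frac{z_1-1}{t},\frac{z_2-1}{t},tz_3\Big]$$
along their common generic fibre. Any two of these rings together generate $K[z_1,z_2,z_3]$, so the resulting scheme $Y$ is separated.

Put $\gamma(s)=(s,\,1/s,\,1/(1-s))$. On the circles $|s|=|t|^{-1}$, $|s|=|t|$ and $|s-1|=|t|$, the point $\gamma(s)$ is an integral point of the first, second and third chart respectively. By the maximum principle on the region bounded by these circles, $|g(\gamma(s))|\le1$ for all $g\in\mathcal O(Y)$ whenever $|s|=|s-1|=1$. But for such $s$, the point $\gamma(s)$ is not an integral point of any chart. So $Y$ is not affine.

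**Example 3.** In Theorem A it is not enough that the generic fibre, or the closed fibre, be merely affine.

The complement of the line $\{t=x=0\}$ in $\operatorname{Spec}R[x,z]$ is not affine. Its generic fibre is $\mathbb A^2$ and its closed fibre is $\mathbb G_m\times\mathbb A^1$.

The complement of the line $\{t=x=z+1=0\}$ in $\operatorname{Spec}R[x,y,z]/(xy-z(z+1))$ is not affine either. Its generic fibre is an affine quadric and its closed fibre is $\mathbb A^2$.
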